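\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\vol}{vol}

\title{Finiteness of CAT(0) groups with bounded entropy, diameter and dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cavallucci and Sambusetti proved that only finitely many groups act discretely and nonsingularly, with bounded codiameter, on uniformly packed, geodesically complete CAT(0) spaces. We replace the packing hypothesis by bounds on entropy and dimension. For groups with bounded torsion we also remove geodesic completeness. In particular, in each dimension there are only finitely many homotopy types of closed nonpositively curved manifolds with bounded entropy and diameter. No lower curvature bound and no hyperbolicity constant is assumed. The main tool is an explicit Bishop--Gromov inequality for geometric actions on CAT(0) spaces that involves only the entropy, the codiameter and the dimension.
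\end{abstract}

\maketitle

\section{Introduction}

Let a group $\Gamma$ act by isometries on a metric space $X$, and fix $x\in X$. We write
\[
|g|=d(x,gx),\qquad \Gamma(R)=\Gamma_x(R)=\{g\in\Gamma: |g|<R\}.
\]
The action is \emph{proper} if all the sets $\Gamma(R)$ are finite. It is \emph{geometric} if it is also cocompact. Actions need not be faithful. The \emph{codiameter} of a geometric action is $\diam(\Gamma\backslash X)$, and its \emph{entropy} is
\[
\Ent(X)=\limsup_{R\to\infty}\frac1R\log\#\Gamma(R).
\]
Their product is invariant under rescaling. All CAT(0) spaces in this paper are proper, and $\dim$ denotes topological dimension. A \emph{CAT(0) group} is a group that acts geometrically on a CAT(0) space. For a closed nonpositively curved manifold $M$, the number $\Ent(\widetilde M)$ is the volume entropy, which equals the topological entropy of the geodesic flow \cite{Man}.

\subsection*{Previous results}
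A space is \emph{$(P,r_0)$-packed} if no closed ball of radius $3r_0$ contains more than $P$ points at mutual distances greater than $2r_0$. An action is \emph{nonsingular} if some point has trivial stabilizer. The best finiteness theorem for CAT(0) groups known to us is the following.

\medskip
\noindent\textbf{Theorem} (Cavallucci--Sambusetti \cite{CS1}).
\emph{Given $P,r_0,D$, only finitely many groups act geometrically and nonsingularly, with codiameter at most $D$, on a geodesically complete $(P,r_0)$-packed CAT(0) space.}
\medskip

The convergence and compactness theorems in the sequels \cite{CS2,Cav} also assume packing and geodesic completeness. Packing plays the role of a lower curvature bound. For geodesically complete CAT(0) spaces it implies
\begin{equation}\label{eq:CS}
\dim X\le P/2,\qquad \Ent(X)\le \log(1+P)/r_0;
\end{equation}
see \cite[Proposition 2.3 and \S5.2]{CS1}.

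Finiteness under a bound on entropy alone, in place of packing, was known under additional hypotheses of hyperbolic type. Besson, Courtois, Gallot and Sambusetti proved a Bishop--Gromov inequality for geometric actions on $\delta$-hyperbolic spaces \cite[Theorem 5.1]{BCGS1}. They deduced that only finitely many torsion-free groups occur when the entropy, the codiameter \emph{and} $\delta$ are bounded \cite{BCGS2}. Cerocchi and Sambusetti \cite{CeS} proved finiteness theorems under entropy and diameter bounds for classes of groups with acylindrical splittings. After their Corollary 5 they pose the open question whether finiteness extends to all closed negatively curved manifolds with bounded entropy and diameter.

\subsection*{New results}
Throughout, $n\ge1$ is an integer, and groups are counted up to isomorphism.

\begin{mainthm}\label{thm:A}
Given $n$, $E$ and $N$, only finitely many groups $\Gamma$ act geometrically on a CAT(0) space $X$ in such a way that
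\[
\dim X\le n,\qquad \Ent(X)\cdot\diam(\Gamma\backslash X)\le E,
\]
and at least one of the following holds:
\begin{enumerate}
\item[(a)] every finite subgroup of $\Gamma$ has order at most $N$;
\item[(b)] $X$ is geodesically complete and some point of $X$ has a stabilizer of order at most $N$.
\end{enumerate}
\end{mainthm}

By \eqref{eq:CS}, case (b) with $N=1$ contains the theorem of Cavallucci and Sambusetti. Our proof does not use their theorem. Case (a) covers all torsion-free groups and does not require geodesic completeness.

None of the three bounds can be omitted. The groups $\Z^k$ show this for $n$, and free groups show it for $E$. The tree lattices of Bass and Kulkarni \cite{BK} show it for $N$, as explained in \cite[Remark 5.3]{CS1}. Nor can ``CAT(0)'' be weakened to ``contractible'', as the lattices of the three-dimensional Heisenberg group show.

Theorem \ref{thm:A} rests on two independent results. The first turns the asymptotic information carried by entropy into information at the scale of the codiameter.

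\begin{mainthm}\label{thm:B}
Let $\Gamma$ act geometrically on a CAT(0) space $X$ with $\dim X\le n$, $\Ent(X)\le H$ and codiameter at most $D$, where $D>0$. Put $c_n=(10n+10)^{2n+3}$. Then for every $x\in X$ and all $R\ge r\ge 32(n+1)^2D$,
\[
\frac{\#\Gamma_x(R)}{\#\Gamma_x(r)}\le\Big(\frac{2R}{r}\Big)^{c_n}e^{c_nHR}.
\]
\end{mainthm}

The second says that doubling at a single scale forces finiteness. The space on which doubling holds need not be the CAT(0) space.

\begin{mainthm}\label{thm:C}
Given $K$ and $N$, there are only finitely many CAT(0) groups $\Gamma$ with the following two properties. Every finite subgroup of $\Gamma$ has order at most $N$. The group $\Gamma$ acts properly by isometries on a simply connected geodesic space $Y$ so that
\[
\#\Gamma_y(5r)\le K\,\#\Gamma_y(r)\quad\text{for some } y\in Y \text{ and some } r>\diam(\Gamma\backslash Y).
\]
\end{mainthm}

\begin{maincor}\label{cor:D}
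Fix $n$, $E$ and $D>0$.
\begin{enumerate}
\item Closed Riemannian $n$-manifolds $M$ of nonpositive sectional curvature with $\Ent(\widetilde M)\diam M\le E$ fall into finitely many homotopy types. If $n\ge5$, they fall into finitely many diffeomorphism types.
\item A family of geodesically complete CAT(0) spaces with geometric actions of codiameter at most $D$ is uniformly packed if and only if the dimensions and entropies of its members are bounded.
\item There is $\eta_n>0$ with the following property. If $\Gamma$ acts geometrically on a CAT(0) space $X$ with $\dim X\le n$ and $\Ent(X)\diam(\Gamma\backslash X)\le\eta_n$, then $\Gamma$ is virtually abelian. If $X$ is also geodesically complete, then it is a Euclidean space.
\item Only finitely many homotopy types of closed $n$-manifolds admit both a metric of nonpositive sectional curvature and a possibly different metric with $\mathrm{Ric}\ge-(n-1)$ and diameter at most $D$.
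\end{enumerate}
\end{maincor}

Part (1) answers the question of Cerocchi and Sambusetti in each fixed dimension: up to homotopy equivalence for all $n$, and up to diffeomorphism for $n\ge5$. Part (2) shows that, for geometric actions of bounded codiameter, the packing hypothesis in \cite{CS1,CS2} follows from bounds on entropy and dimension. Part (3) improves the entropy-rigidity theorem of \cite{CS2}, in which the gap depends on the packing constants.

\subsection*{Methods and credits}
To prove Theorem \ref{thm:B}, we choose $n+1$ random orbit points, using Poincar\'e series with very different exponents. If the points are far from the base point, then with high probability the angles between them are at most about $\pi/2$. A single point is then substantially closer to all of them than the base point is. Helly's theorem shows that this is improbable. The nearest-point argument in Lemma \ref{lem:helly} is adapted from the standard proofs of the fractional and colourful Helly theorems; compare \cite[Chapter 8]{Mat}.

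The plan of combining doubling, the theorem of Breuillard, Green and Tao \cite{BGT}, and short presentations comes from \cite{BCGS2}. The use of commensurated abelian subgroups comes from \cite{CM,CS1}. In Theorem \ref{thm:C} we replace the metric splitting and renormalization of \cite{CS1} by Freiman's theorem and lattice reduction. Because we use \cite{BGT}, we obtain no explicit bound on the number of groups.

\section{The Bishop--Gromov inequality}

We use three standard facts about a CAT(0) space $X$. First, if $q\in[x,p']$ and $d(x,q)=\theta\, d(x,p')$, then for all $p\in X$,
\begin{equation}\label{eq:cat}
d(q,p)^2\le(1-\theta)d(x,p)^2+\theta\, d(p',p)^2-\theta(1-\theta)d(x,p')^2 .
\end{equation}
Second, a nonempty closed convex set $C$ has a unique point $c$ nearest to $x$, and
\begin{equation}\label{eq:proj}
d(x,p)^2\ge d(x,c)^2+d(c,p)^2\qquad\text{for all }p\in C;
\end{equation}
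see \cite[II.2.4]{BH}. Third, Helly's theorem holds. That is, if $\dim X\le n$ and every $n+1$ members of a finite family of convex sets have a common point, then the whole family has a common point \cite[Theorem 1.1]{Iv}; see also \cite[Proposition 5.3]{Kl}.

In this section we fix $x\in X$ and put
\[
m=n+1,\qquad \eps=\frac1{2m},\qquad T=\frac8{\eps^2}=32m^2,\qquad \Lambda=\frac{24}{\eps^2}=96m^2 .
\]

\subsection{Two geometric lemmas}

\begin{lemma}\label{lem:helly}
Suppose that $\dim X\le n$. Let $C_0,\dots,C_n$ be closed convex sets with a common point, and let $y_i$ be the point of $\bigcap_{j\ne i}C_j$ nearest to $x$. Then $y_i\in C_i$ for some $i$.
\end{lemma}

\begin{proof}
Choose $i$ so that $\varrho=d(x,y_i)$ is maximal. Any $n+1$ of the $n+2$ convex sets $\bar B(x,\varrho),C_0,\dots,C_n$ have a common point. By Helly's theorem, all of them contain some point $y$. This point lies in $\bigcap_{j\ne i}C_j$ and satisfies $d(x,y)\le d(x,y_i)$. By uniqueness of the nearest point, $y_i=y\in C_i$.
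\end{proof}

\begin{lemma}\label{lem:common}
Let $p_0,\dots,p_n\in X$ and $r_i=d(x,p_i)$. Suppose that $r_i\ge T$ for all $i$, and that $d(p_i,p_j)\le r_i+\eps r_j$ whenever $i<j$. Then there is $y\in X$ with $d(y,p_j)\le r_j-4$ for all $j$.
\end{lemma}

\begin{proof}
Squaring the hypothesis gives the symmetric inequality
\[
d(p_i,p_j)^2\le r_i^2+r_j^2+2\eps r_ir_j\qquad(i\ne j).
\]
Let $t=\eps T$, and let $q_i\in[x,p_i]$ be at distance $t$ from $x$. By \eqref{eq:cat} with $\theta=t/r_i$,
\[
d(q_i,p_j)^2\le r_j^2+t^2+2\eps tr_j\qquad(i\ne j).
\]
Also $d(q_j,p_j)^2=r_j^2+t^2-2tr_j$.

Put $q'_0=q_0$. For $i\ge1$, let $q'_i$ be the point at fraction $1/(i+1)$ of the way from $q'_{i-1}$ to $q_i$. Then $y=q'_n$ satisfies $f(y)\le\frac1m\sum_if(q_i)$ for every convex function $f$. Taking $f=d(\cdot,p_j)^2$ gives
\[
d(y,p_j)^2\le r_j^2+t^2-2tr_j\,\frac{1-n\eps}{m}.
\]
We have $(1-n\eps)/m\ge\eps$, $t^2\le\eps tr_j$ and $\eps t=8$. Hence $d(y,p_j)^2\le r_j^2-8r_j\le(r_j-4)^2$.
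\end{proof}

\subsection{Two probabilistic lemmas}
In this subsection $\Gamma$ acts geometrically on $X$ with codiameter at most $1$. For $s>\Ent(X)$, define a probability measure $\mu_s$ on $\Gamma$ by
\[
\mu_s(g)=\frac{e^{-s|g|}}{Z(s)},\qquad Z(s)=\sum_{g\in\Gamma}e^{-s|g|}<\infty .
\]
Note that $\mu_s(g^{-1})=\mu_s(g)$.

\begin{lemma}\label{lem:tail}
For every $y\in X$ and $a\ge0$,
\[
\mu_s\{g: d(y,gx)\le|g|-a\}\le e^{-s(a-1)} .
\]
\end{lemma}

\begin{proof}
Choose $h\in\Gamma$ with $d(y,hx)\le1$. Every $g$ in the given set satisfies $|h^{-1}g|\le|g|-a+1$, so $\mu_s(g)\le e^{-s(a-1)}\mu_s(h^{-1}g)$. Now sum over $g$.
\end{proof}

\begin{lemma}\label{lem:angle}
Let $s\ge1$, $s>\Ent(X)$ and $s'\ge\Lambda s$. Let $z$ and $g$ be independent random elements with laws $\mu_s$ and $\mu_{s'}$, respectively. Then
\[
\Prob\big[\,|g|\ge T\ \text{ and }\ d(zx,gx)\ge|z|+\eps|g|\,\big]\le2e^{-sT}.
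\]
\end{lemma}

\begin{proof}
Make the bijective change of variables $u=g^{-1}$, $w=g^{-1}z$. Then
\[
|u|=|g|,\qquad |w|=d(zx,gx),\qquad d(ux,wx)=|z|.
\]
Since $|w|\le|u|+|z|$, we have $\mu_s(z)\le e^{s|u|}\mu_s(w)$. For each integer $j\ge T$, put
\[
U_j(w)=\{u\in\Gamma:\ j\le|u|<j+1,\ \ d(ux,wx)\le|w|-\eps j\}.
\]
On the event in the statement, $u\in U_j(w)$ for $j=\lfloor|u|\rfloor$, and $|u|\le2j$. So the probability of this event is at most
\begin{equation}\label{eq:sum}
\sum_{w\in\Gamma}\mu_s(w)\sum_{j\ge T}e^{2sj}\,\mu_{s'}(U_j(w)).
\end{equation}

Fix $w$ and $j$ with $U_j(w)\ne\emptyset$. Then $|w|\ge\eps j$. Let $c\in[x,wx]$ be at distance $\eps j$ from $x$. This is the point of the convex set $\bar B(wx,|w|-\eps j)$ nearest to $x$. For $u\in U_j(w)$, inequality \eqref{eq:proj} gives
\[
d(c,ux)\le\sqrt{|u|^2-\eps^2j^2}\le|u|-\frac{\eps^2j^2}{2|u|}\le|u|-\frac{\eps^2j}{4}.
\]
The point $c$ does not depend on $u$, so Lemma \ref{lem:tail} applies. Since $\eps^2j/8\ge1$ and $s'\eps^2\ge24s$, it gives
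\[
\mu_{s'}(U_j(w))\le e^{-s'(\eps^2j/4-1)}\le e^{-s'\eps^2j/8}\le e^{-3sj}.
\]
Therefore \eqref{eq:sum} is at most $\sum_{j\ge T}e^{-sj}\le2e^{-sT}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
We first show that for every $r\ge32m^2D$,
\begin{equation}\label{eq:doubling}
\#\Gamma(2r)\le2\exp\!\big(\Lambda^n(64m^3+2Hr)\big)\,\#\Gamma(r).
\end{equation}
Multiply the metric by $T/r$. The radius $r$ becomes $T$, the codiameter becomes at most $1$, and the entropy becomes at most $h=Hr/T$. Put
\[
s_i=\Lambda^i(h+m)\qquad(0\le i\le n).
\]
Let $g_0,\dots,g_n$ be independent, with $g_i$ of law $\mu_{s_i}$. Consider the random closed convex sets
\[
C_i=\{y\in X: d(y,g_ix)\le|g_i|-4\}.
\]

Whenever $\bigcap_{j\ne i}C_j$ is nonempty, let $y_i$ be its point nearest to $x$. This point depends only on $(g_j)_{j\ne i}$. Conditionally on those elements, Lemma \ref{lem:tail} bounds the probability of $y_i\in C_i$ by $e^{-3s_i}\le e^{-3m}$. By Lemma \ref{lem:helly},
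\[
\Prob[\,C_0\cap\dots\cap C_n\ne\emptyset\,]\le me^{-3m}.
\]

Suppose that $|g_i|\ge T$ for all $i$. By Lemma \ref{lem:common}, either the sets $C_i$ have a common point, or $d(g_ix,g_jx)>|g_i|+\eps|g_j|$ for some $i<j$. Applying Lemma \ref{lem:angle} to each of the $\binom m2$ pairs, we obtain
\[
\prod_{i=0}^n\mu_{s_i}\{g:|g|\ge T\}\le me^{-3m}+m(m-1)e^{-mT}\le m^2e^{-3m}<2^{-m}.
\]
Hence $\mu_{s_i}(\Gamma(T))>1/2$ for some $i$. For this $i$,
\[
e^{-2Ts_i}\,\#\Gamma(2T)\le Z(s_i)\le2\sum_{g\in\Gamma(T)}e^{-s_i|g|}\le2\,\#\Gamma(T).
\]
Since $2Ts_i\le2Ts_n=\Lambda^n(64m^3+2Hr)$, this proves \eqref{eq:doubling}.

Now return to the original metric. Let $k=\lceil\log_2(R/r)\rceil$, so that $R\le2^kr\le2R$. Applying \eqref{eq:doubling} at the radii $r,2r,\dots,2^{k-1}r$ gives
\[
\frac{\#\Gamma(R)}{\#\Gamma(r)}\le\big(2e^{64m^3\Lambda^n}\big)^ke^{4\Lambda^nHR}\le\Big(\frac{2R}r\Big)^{100m^3\Lambda^n}e^{4\Lambda^nHR}.
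\]
Finally, $100m^3\Lambda^n\le(10m)^{2n+3}=c_n$. \qed

\section{Approximate subgroups of CAT(0) groups}

A finite subset $S$ of a group is a \emph{$K$-approximate group} if $1\in S=S^{-1}$ and $S^2$ is covered by at most $K$ left translates of $S$. In that case $S^j$ is covered by at most $K^{j-1}$ left translates of $S$. The definition in \cite{BGT} asks for a symmetric set of translating elements, which changes $K$ by at most a factor of $2$.

\begin{lemma}\label{lem:cover}
For any proper isometric action and any $R,r>0$, there is $\Phi\subset\Gamma(R)$ with
\[
\Gamma(R)\subset\Phi\,\Gamma(2r),\qquad \#\Phi\le\#\Gamma(R+r)/\#\Gamma(r).
\]
In particular, if $\#\Gamma(5r)\le K\,\#\Gamma(r)$, then $\Gamma(2r)$ is a $K$-approximate group.
\end{lemma}

\begin{proof}
Take $\Phi\subset\Gamma(R)$ maximal such that the sets $f\Gamma(r)$, $f\in\Phi$, are disjoint. These sets lie in $\Gamma(R+r)$, which gives the bound on $\#\Phi$. For $g\in\Gamma(R)$, the set $g\Gamma(r)$ meets some $f\Gamma(r)$, so $g\in f\Gamma(2r)$. For the last assertion take $R=4r$.
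\end{proof}

We quote two structure theorems.

\begin{theorem}[Breuillard--Green--Tao {\cite[Theorem 1.6]{BGT}}]\label{thm:BGT}
For each $K$ there is an integer $C(K)$ with the following property. Every $K$-approximate group in a group $\Gamma$ is covered by at most $C(K)$ left cosets of a subgroup $G\le\Gamma$ whose quotient by some finite normal subgroup is nilpotent and generated by at most $C(K)$ elements.
\end{theorem}

Such a group $G$ is virtually nilpotent. In a finitely generated nilpotent group, the elements of finite order form a finite subgroup. Hence the elements of finite order in $G$ form a finite normal subgroup $W$, which we call its \emph{torsion subgroup}. The quotient $G/W$ is torsion-free nilpotent.

\begin{theorem}[Freiman--Ruzsa; see {\cite[Theorem 2.1]{BGT}}]\label{thm:FR}
Let $B$ be a $K$-approximate group in a torsion-free abelian group. Then $B^4$ contains a progression
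\[
Q=\{u_1^{j_1}\cdots u_l^{j_l}:\ j_i\in\Z,\ |j_i|\le L_i\}
\]
such that $l$ and $\#B/\#Q$ are bounded above in terms of $K$.
\end{theorem}

In the rest of this section and in the next, \emph{bounded} means bounded above in terms of $K$ and $N$ only.

\begin{proposition}\label{prop:abelian}
Let $\Gamma$ be a CAT(0) group whose finite subgroups have order at most $N$, and let $S\subset\Gamma$ be a $K$-approximate group. Then there are a free abelian subgroup $A\le\Gamma$ of bounded rank $k\ge0$ and a bounded integer $q\ge1$ such that:
\begin{enumerate}
\item[(i)] $A$ is generated by $A\cap S^8$;
\item[(ii)] $S$ meets a bounded number of right cosets $Ag$;
\item[(iii)] $sa^qs^{-1}\in A$ for all $s\in S$ and $a\in A$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a free abelian subgroup.}
Let $G$ be given by Theorem \ref{thm:BGT}, and let $W$ be its torsion subgroup. Then $\#W\le N$, so $G$ has a generating set of bounded size. By the Solvable Subgroup Theorem \cite[II.7.8]{BH}, $G$ is virtually abelian. A torsion-free nilpotent group that is virtually abelian is abelian, because roots are unique in it. Thus $G/W$ is abelian, and every conjugacy class of $G$ has at most $N$ elements.

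The centre of $G$ is the intersection of the centralizers of the generators, so it has bounded index. It is a finitely generated abelian group whose torsion subgroup has order at most $N$. Therefore $G$ has a free abelian subgroup $A_1$ of bounded index, and $S$ is covered by a bounded number $C_1$ of left cosets of $A_1$.

\emph{Step 2: a large progression.}
Put $B=S^2\cap A_1$. Some coset $s_0A_1$ with $s_0\in S$ contains at least $\#S/C_1$ elements of $S$. Multiplying these by $s_0^{-1}$ shows that $\#B\ge\#S/C_1$.

The set $B^2\subset S^4\cap A_1$ is covered by at most $K^3$ sets of the form $fS\cap A_1$. If $a\in fS\cap A_1$, then $fS\cap A_1\subset aB$. So $B$ is a $K^3$-approximate group. Theorem \ref{thm:FR} gives a progression $Q\subset S^8\cap A_1$ for which both $l$ and
\[
J(Q):=K^{17}\,\#S/\#Q
\]
are bounded.

\emph{Step 3: discarding short sides.}
If $L_i<J(Q)$ for some $i$, delete the generator $u_i$. The resulting progression $Q'\subset Q$ satisfies $\#Q\le(2L_i+1)\#Q'$, so $J(Q')\le(2J(Q)+1)J(Q)$. This can be repeated at most $l$ times. We end with a progression, again denoted by $Q$ and possibly equal to $\{1\}$, such that $J=J(Q)$ is bounded and every remaining side satisfies $L_i\ge J$.

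Let $A=\langle Q\rangle$. It is free abelian of rank at most $l$, and it satisfies (i). If $g_1,\dots,g_\nu\in S^{10}$ lie in distinct left cosets of $A$, then the sets $g_iQ$ are disjoint subsets of $S^{18}$. Since $\#S^{18}\le K^{17}\#S$, the set $S^{10}$ meets at most $J$ left cosets of $A$. As $S$ is symmetric, (ii) follows. It also follows that $J\ge1$, so the remaining $u_i$ lie in $Q$ and generate $A$.

Let $s\in S$. The elements $su_i^js^{-1}$ with $0\le j\le\lfloor J\rfloor$ lie in $S^{10}$, so two of these exponents give the same left coset of $A$. Hence $su_i^js^{-1}\in A$ for some $1\le j\le\lfloor J\rfloor$. Thus (iii) holds with $q=\lfloor J\rfloor!$.
\end{proof}

\section{Bounded presentations}

A subgroup $A\le\Gamma$ is \emph{commensurated} if, for all $g\in\Gamma$, the group $A\cap gAg^{-1}$ has finite index in both $A$ and $gAg^{-1}$. The next lemma is essentially known; compare \cite{CM,LM}. We include a proof that makes no minimality or geodesic completeness assumption.

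\begin{lemma}\label{lem:rho}
Let $A\cong\Z^k$ be a commensurated subgroup of a CAT(0) group $\Gamma$. Then there are a $k$-dimensional Euclidean space $V$ and a homomorphism $\rho\colon\Gamma\to\Isom(V)$ that maps $A$ isomorphically onto a lattice of translations.
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Let $\Gamma$ act geometrically on a CAT(0) space $X$. We use the Flat Torus Theorem \cite[II.7.1]{BH}. For every subgroup $A'\cong\Z^k$, the common minimal set $\Min(A')$ is nonempty and convex, and it splits as $Y'\times\R^k$. The group $A'$ acts trivially on $Y'$ and as a lattice of translations on $\R^k$. In particular, the fibres $\{y\}\times\R^k$ are exactly the convex hulls of the $A'$-orbits in $\Min(A')$.

Let $V$ be a fibre of $\Min(A)$, and let $\pi_V$ be the nearest-point projection onto $V$. Define $\rho(g)=\pi_V\circ g|_V$.

Given $g,h\in\Gamma$, the group $A'=A\cap gAg^{-1}\cap(gh)A(gh)^{-1}$ acts as a lattice of translations on each of the flats $V$, $gV$ and $ghV$. Every point of these flats lies on an axis of every nontrivial element of $A'$, so the flats lie in $\Min(A')$. Each is the convex hull of an $A'$-orbit, so each is a fibre of $\Min(A')$.

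The projection from one fibre to another has the form $(y,v)\mapsto(y',v)$. Hence $\rho(g)$ is an isometry of $V$, and $\pi_V\pi_{gV}=\pi_V$ on $ghV$. Therefore, on $V$,
\[
\rho(g)\rho(h)=\pi_V\,g\,\pi_V\,h=\pi_V\,\pi_{gV}\,gh=\pi_V\,gh=\rho(gh).
\]
Finally, $\rho(a)=a|_V$ for $a\in A$.
\end{proof}

We have no control over the shape of the lattice $\rho(A)$. The next lemma shows that none is needed.

\begin{lemma}\label{lem:reduction}
Let $L$ be a lattice in a $k$-dimensional Euclidean vector space, and let $q\ge1$ be an integer. Then $L$ has a basis in which every orthogonal map $M$ with $qM(L)\subset L$ has matrix entries bounded in absolute value in terms of $k$ and $q$ only.
\end{lemma}

\begin{proof}
Take a reduced basis $b_1,\dots,b_k$ in the sense of \cite{LLL}. Let $b_1^*,\dots,b_k^*$ be its Gram--Schmidt orthogonalization, and put $\ell_i=\|b_i^*\|$. Reducedness gives
\[
b_j=b_j^*+\sum_{i<j}\beta_{ij}b_i^*\ \text{ with } |\beta_{ij}|\le\tfrac12,\qquad \ell_{i+1}\ge\ell_i/2 .
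\]
The change of basis from $(b_i)$ to $(b_i^*)$ is unitriangular, and it and its inverse have entries bounded in terms of $k$. So it suffices to bound the entries
\[
M_{ij}=\langle Mb_j^*,b_i^*\rangle/\ell_i^2
\]
of $M$ in the basis $(b_i^*)$. They satisfy $|M_{ij}|\le\ell_j/\ell_i$, which is at most $2^k$ when $j\le i$.

Let $i<j$ and put $C=qk4^k$. If $\ell_{p+1}\le C\ell_p$ for all $i\le p<j$, then $|M_{ij}|\le C^k$.

Otherwise choose $p$ with $i\le p<j$ and $\ell_{p+1}>C\ell_p$. Let $V_p$ be the span of $b_1,\dots,b_p$. Looking at its last nonzero coordinate, we see that a lattice vector outside $V_p$ has length at least
\[
\min_{\nu>p}\ell_\nu\ge2^{-k}\ell_{p+1}>qk2^k\ell_p .
\]
For $\nu\le p$, the lattice vector $qMb_\nu$ has length $q\|b_\nu\|\le qk2^k\ell_p$, so it lies in $V_p$. Thus $M$ preserves $V_p$. Being orthogonal, it also preserves $V_p^\perp$. Since $b_i^*\in V_p$ and $b_j^*\in V_p^\perp$, we get $M_{ij}=0$.
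\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We show that $\Gamma$ has a presentation with a bounded number of generators and with relators of bounded length. There are only finitely many such presentations.

\emph{Step 1: an initial presentation.}
Put $S=\Gamma_y(2r)$. By Lemma \ref{lem:cover}, it is a $K$-approximate group. The open ball $U=B(y,r)$ is path-connected, its translates cover $Y$, and $S=\{g:gU\cap U\ne\emptyset\}$. By Macbeath's theorem \cite[I.8.10]{BH}, the group $\Gamma$ is presented by the generating set $S$ and those relations
\begin{equation}\label{eq:macbeath}
s_1\cdots s_l=1\qquad(s_i\in S,\ l\le3)
\end{equation}
that hold in $\Gamma$. However, $\#S$ need not be bounded.

\emph{Step 2: new generators.}
Let $A$, $k$ and $q$ be given by Proposition \ref{prop:abelian}. By (iii), the group $A\cap sAs^{-1}$ has rank $k$ for every $s\in S$. Since $S$ generates $\Gamma$, the subgroup $A$ is commensurated. Take $\rho$ and $V$ from Lemma \ref{lem:rho}. Choose an origin in $V$, and choose a basis of the lattice $\rho(A)$ as in Lemma \ref{lem:reduction}.

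Use this basis to identify $V$ with $\R^k$ as a vector space. Let $a_1,\dots,a_k$ be the corresponding basis of $A$, and write $a^v=a_1^{v(1)}\cdots a_k^{v(k)}$ for $v\in\Z^k$. Thus $\rho(a^v)$ is translation by $v$.

Let $At_1,\dots,At_p$ be the right cosets that meet $S$. By (ii), $p$ is bounded. Multiplying $t_i$ on the left by an element of $A$, we arrange that $\rho(t_i)(0)\in[0,1)^k$. Let $M_i$ be the linear part of $\rho(t_i)$. By (iii), $t_ia^{qv}t_i^{-1}$ lies in $A$, and its image under $\rho$ is translation by $qM_iv$. Hence $qM_i$ is an integer matrix, and
\begin{equation}\label{eq:conj}
t_i\,a^{qv}=a^{qM_iv}\,t_i\qquad(v\in\Z^k).
\end{equation}
By Lemma \ref{lem:reduction}, the entries of $M_i$ are bounded. So all coefficients of the affine maps $\rho(t_i)$ are bounded.

\emph{Step 3: new relations.}
Call a word \emph{short} if it has the form
\[
a^{v_0}t_{i_1}a^{v_1}\cdots t_{i_l}a^{v_l},\qquad l\le8,\quad v_0,\dots,v_l\in\Z^k .
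\]
Call it \emph{normalized} if moreover $v_1,\dots,v_l\in\{0,\dots,q-1\}^k$. Let $\Gamma'$ be the group with generators $a_1,\dots,a_k,t_1,\dots,t_p$ and the following relations:
\begin{enumerate}
\item[(R1)] the $a_j$ commute;
\item[(R2)] the relations \eqref{eq:conj}, for $v$ in the standard basis of $\Z^k$;
\item[(R3)] $w=1$, for every normalized short word $w$ that is trivial in $\Gamma$.
\end{enumerate}
The relations (R1) and (R2) have bounded length. For a word in (R3), applying $\rho$ and evaluating at $0$ gives
\[
v_0=-\rho(t_{i_1}a^{v_1}\cdots t_{i_l}a^{v_l})(0).
\]
The map on the right is a composition of at most $16$ affine maps with bounded coefficients. So the entries of $v_0$ are bounded, and the relations (R3) also have bounded length.

\emph{Step 4: the natural homomorphism $\pi\colon\Gamma'\to\Gamma$ is an isomorphism.}
By (R1) and (R2), the identity \eqref{eq:conj} holds in $\Gamma'$ for all $v\in\Z^k$. In a short word we may therefore reduce $v_l,v_{l-1},\dots,v_1$ modulo $q$ in turn, each time moving the multiple of $q$ to the left. This produces a normalized short word that represents the same element of $\Gamma'$. By (R3), we conclude:
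\begin{equation}\label{eq:short}
\text{a short word that is trivial in $\Gamma$ is trivial in $\Gamma'$.}
\end{equation}

Each $s\in S$ can be written uniquely as $a^vt_i$ in $\Gamma$. Let $\hat s\in\Gamma'$ be the element represented by the same word. By \eqref{eq:short}, the elements $\hat s$ satisfy the relations \eqref{eq:macbeath}. So $s\mapsto\hat s$ extends to a homomorphism $\iota\colon\Gamma\to\Gamma'$ with $\pi\iota=\mathrm{id}$.

It remains to show that $\iota$ is surjective. Suppose that $a^v=s_1\cdots s_8$ in $\Gamma$, with all $s_j\in S$. Then \eqref{eq:short} gives $a^v=\hat s_1\cdots\hat s_8$ in $\Gamma'$. By Proposition \ref{prop:abelian}(i), such vectors $v$ generate $\Z^k$. Hence the image of $\iota$ contains every $a_j$. For each $i$, it also contains an element $\hat s=a^vt_i$, and hence it contains $t_i$.
\end{proof}

\section{Torsion, and the proof of Theorem \ref{thm:A}}

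Geodesic completeness enters only through the following observation.

\begin{lemma}\label{lem:extend}
Let $C$ be a nonempty closed convex subset of a geodesically complete CAT(0) space. If $y\notin C$ and $\delta>0$, then there is a point $y'$ with $d(y,y')=\delta$ and $d(y',C)>\delta$.
\end{lemma}

\begin{proof}
Let $c$ be the point of $C$ nearest to $y$. Extend $[c,y]$ beyond $y$ by length $\delta$, and let $y'$ be the new endpoint. The function $d(\cdot,C)$ is convex along $[c,y']$ and has slope $1$ on $[c,y]$. So $d(y',C)\ge d(y,C)+\delta$.
\end{proof}

The next proposition extends the bound on torsion in \cite{CS1}.

\begin{proposition}\label{prop:torsion}
There is a constant $C(n,E)$ with the following property. Let $\Gamma$ act geometrically on a geodesically complete CAT(0) space $X$ with $\dim X\le n$ and $\Ent(X)\diam(\Gamma\backslash X)\le E$. Then for every finite subgroup $F\le\Gamma$ and every $y\in X$,
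\[
\#F\le C(n,E)\cdot\#\Stab_\Gamma(y).
\]
\end{proposition}

\begin{proof}
If the codiameter is $0$, then $X$ is a point and the claim is trivial. So we rescale to make the codiameter $1$. In this proof, \emph{bounded} means bounded in terms of $n$ and $E$.

The group $\Gamma$ has finitely many conjugacy classes of finite subgroups, and each finite subgroup fixes a point \cite[II.2.8]{BH}. We may therefore assume that $F$ has maximal order among the finite subgroups. We take the base point $x$ to be fixed by $F$. Put
\[
r=32(n+1)^2,\qquad S=\Gamma(2r),\qquad \delta=2r+1,\qquad R=\delta+3 .
\]
By Theorem \ref{thm:B} and Lemma \ref{lem:cover}, the following hold:
\begin{itemize}
\item $S$ is a $K$-approximate group, with $K$ bounded;
\item $\Gamma(2R)$ is covered by a bounded number of left translates of $S$;
\item $\Gamma(R)\subset h_1S\cup\dots\cup h_pS$, with $h_i\in\Gamma(R)$ and $p$ bounded.
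\end{itemize}
Let $G$ be given by Theorem \ref{thm:BGT} for $S$, and let $W$ be its torsion subgroup. Then $\Gamma(2R)$ meets at most $C$ left cosets of $G$, where $C$ is bounded.

The group $h_iFh_i^{-1}$ lies in $\Gamma(2R)$. Hence $W_i=G\cap h_iFh_i^{-1}$ has order at least $\#F/C$. Being finite, $W_i$ is a subgroup of $W$. By maximality of $F$ we have $\#W\le\#F$, so $[W:W_i]\le C$. Therefore $W_0=W_1\cap\dots\cap W_p$ satisfies
\[
\#W_0\ge\#W/C^p\ge\#F/C^{p+1}.
\]

The fixed set $X_0$ of $W_0$ is closed and convex, and it contains all the points $h_ix$. Every point of $\bar B(x,\delta+1)$ is within distance $1$ of $\Gamma(R)x$, and hence within distance $1+2r=\delta$ of some $h_ix$. So $d(\cdot,X_0)\le\delta$ on $\bar B(x,\delta+1)$. Lemma \ref{lem:extend} now shows that $\bar B(x,1)\subset X_0$.

The ball $\bar B(x,1)$ meets the orbit of $y$. Thus $W_0$ is conjugate to a subgroup of $\Stab_\Gamma(y)$, and $\#F\le C^{p+1}\,\#\Stab_\Gamma(y)$.
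\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:torsion}, case (b) reduces to case (a) with $N$ replaced by $C(n,E)N$.

Assume (a). If the codiameter is $0$, then $X$ is a point and $\#\Gamma\le N$. Otherwise rescale to make the codiameter $1$, so that $\Ent(X)\le E$. For $r=32(n+1)^2$, Theorem \ref{thm:B} gives
\[
\#\Gamma(5r)\le10^{c_n}e^{5c_nEr}\,\#\Gamma(r).
\]
Now apply Theorem \ref{thm:C} with $Y=X$.
\end{proof}

\section{Proof of Corollary \ref{cor:D}}

(1) A closed nonpositively curved manifold is aspherical, and its fundamental group is torsion-free. Theorem \ref{thm:A}(a) gives finitely many fundamental groups, and hence finitely many homotopy types. For $n\ge5$, homotopy equivalent closed nonpositively curved $n$-manifolds are homeomorphic \cite{FJ}. A closed topological manifold of dimension at least $5$ carries only finitely many smooth structures up to diffeomorphism \cite{KS}.

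\smallskip
(2) One direction is \eqref{eq:CS}. For the other, suppose that $\dim X\le n$ and $\Ent(X)\le H$. Put $r=32(n+1)^2D$ and $r_0=r+D$. Let $x\in X$, and let $y_1,\dots,y_P\in\bar B(x,3r_0)$ be at mutual distances greater than $2r_0$. Choose $g_i\in\Gamma$ with $d(g_ix,y_i)\le D$. The sets $g_i\Gamma_x(r)$ are disjoint and lie in $\Gamma_x(4r+4D)\subset\Gamma_x(5r)$. By Theorem \ref{thm:B},
\[
P\le10^{c_n}e^{5c_nHr}.
\]
This direction does not use geodesic completeness.

\smallskip
(3) Put $K=10^{c_n}e^{5c_n}$, and let $C=C(K)$ be as in Theorem \ref{thm:BGT}. Set $r=\max\{32(n+1)^2,2C\}$ and $\eta_n=1/r$. We may assume that the codiameter is $1$, so that $\Ent(X)\le1/r$.

By Theorem \ref{thm:B} and Lemma \ref{lem:cover}, $\Gamma(2r)$ is a $K$-approximate group. It therefore meets at most $C$ left cosets of a virtually nilpotent subgroup $G$. The symmetric set $\Sigma=\Gamma(3)$ generates $\Gamma$, and $\Sigma^C\subset\Gamma(2r)$. So the inclusions $G\subset\Sigma G\subset\dots\subset\Sigma^CG$ cannot all be strict. If $\Sigma^jG=\Sigma^{j+1}G$, then $\Sigma^jG=\Gamma$. Hence $G$ has finite index, and $\Gamma$ is virtually abelian by \cite[II.7.8]{BH}.

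By the Flat Torus Theorem, a finite-index free abelian subgroup of $\Gamma$ preserves a flat $V\subset X$. This subgroup acts cocompactly on $X$, so $d(\cdot,V)$ is bounded. If $X$ is geodesically complete, Lemma \ref{lem:extend} gives $X=V$.

\smallskip
(4) The first metric shows that $M$ is aspherical and that $\Gamma=\pi_1(M)$ is a torsion-free CAT(0) group. Let $Y$ be the universal cover of $M$ with the second metric, and let $y\in Y$. The Dirichlet domain at $y$ lies in $\bar B(y,D)$, so
\[
\#\Gamma_y(10D)\vol M\le\vol B(y,11D),\qquad \vol B(y,D)\le\#\Gamma_y(2D)\vol M .
\]
The classical Bishop--Gromov inequality now bounds $\#\Gamma_y(10D)/\#\Gamma_y(2D)$ in terms of $n$ and $D$. Apply Theorem \ref{thm:C} with $r=2D$ and $N=1$. \qed

\begin{thebibliography}{BCGS2}

\bibitem[BK]{BK} H. Bass and R. Kulkarni, \emph{Uniform tree lattices}, J. Amer. Math. Soc. 3 (1990), 843--902.

\bibitem[BCGS1]{BCGS1} G. Besson, G. Courtois, S. Gallot and A. Sambusetti, \emph{Curvature-free Margulis lemma for Gromov-hyperbolic spaces}, arXiv:1712.08386.

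\bibitem[BCGS2]{BCGS2} G. Besson, G. Courtois, S. Gallot and A. Sambusetti, \emph{Finiteness theorems for Gromov-hyperbolic spaces and groups}, arXiv:2109.13025.

\bibitem[BGT]{BGT} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012), 115--221; arXiv:1110.5008.

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem[CM]{CM} P.-E. Caprace and N. Monod, \emph{Erratum and addenda to ``Isometry groups of non-positively curved spaces: discrete subgroups''}, 2019.

\bibitem[Cav]{Cav} N. Cavallucci, \emph{A GH-compactification of CAT(0)-groups via totally disconnected, unimodular actions}, arXiv:2307.05640.

\bibitem[CS1]{CS1} N. Cavallucci and A. Sambusetti, \emph{Finiteness of CAT(0) group actions}, arXiv:2304.10763.

\bibitem[CS2]{CS2} N. Cavallucci and A. Sambusetti, \emph{Convergence and collapsing of CAT(0)-lattices}, arXiv:2405.01595.

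\bibitem[CeS]{CeS} F. Cerocchi and A. Sambusetti, \emph{Entropy and finiteness of groups with acylindrical splittings}, arXiv:1711.06210.

\bibitem[FJ]{FJ} F. T. Farrell and L. E. Jones, \emph{Topological rigidity for compact non-positively curved manifolds}, Proc. Sympos. Pure Math. 54, Part 3 (1993), 229--274.

\bibitem[Iv]{Iv} S. Ivanov, \emph{On Helly's theorem in geodesic spaces}, Electron. Res. Announc. Math. Sci. 21 (2014), 109--112; arXiv:1401.6654.

\bibitem[KS]{KS} R. Kirby and L. Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Ann. of Math. Studies 88, Princeton, 1977.

\bibitem[Kl]{Kl} B. Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999), 409--456.

\bibitem[LM]{LM} I. Leary and A. Minasyan, \emph{Commensurating HNN extensions: nonpositive curvature and biautomaticity}, Geom. Topol. 25 (2021), 1819--1860.

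\bibitem[LLL]{LLL} A. K. Lenstra, H. W. Lenstra and L. Lov\'asz, \emph{Factoring polynomials with rational coefficients}, Math. Ann. 261 (1982), 515--534.

\bibitem[Man]{Man} A. Manning, \emph{Topological entropy for geodesic flows}, Ann. of Math. 110 (1979), 567--573.

\bibitem[Mat]{Mat} J. Matou\v{s}ek, \emph{Lectures on Discrete Geometry}, Springer, 2002.

\end{thebibliography}

\end{document}
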